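\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\newtheorem{ex}[df]{Example}

\newcommand{\pf}{\noindent{\sc Proof.}\ }
\newcommand{\boom}{\quad\rule{.9ex}{1.1ex}\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\da}{\partial}

\begin{document}

\title{{\bf COMPLEMENTARY FOLIATIONS AND THE EXISTENCE OF VACANT DOUBLE LIE ALGEBROIDS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In this paper we solve the existence problem for pairs of complementary
foliations on closed manifolds. We prove that if $TM = A\oplus B$, and each
of $A$ and $B$ can be deformed to a foliation on its own, then the two can be
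deformed to foliations simultaneously, remaining complementary throughout. By
Thurston's theorems the hypothesis is a matter of homotopy theory alone. The
result may be read in three ways.

Firstly, complementary foliations are the matched pairs of Lie algebroids whose
sum is $TM$. They are therefore, by a theorem of Mackenzie \cite{Mackenzie},
vacant double Lie algebroids. We determine exactly which double vector bundles
carry a structure of this kind, and find that the compatibility between the
horizontal and the vertical structures imposes no topological condition.

Secondly, a pair of complementary foliations is a local product structure, and
when the two dimensions agree it is a para--complex structure. The theorem
thus settles the real counterpart of the problem of deforming an almost complex
structure to a complex one.

Thirdly, in dimension four the hypothesis always holds, so that every splitting
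of the tangent bundle is homotopic to an integrable one. In particular a closed
simply connected four--manifold is locally a product if and only if $b^+$ and
$b^-$ are both odd.

We start from a theorem of Meigniez \cite{Meigniez}, which provides two
foliations that are complementary outside finitely many standard pieces. Our
contribution is to remove these pieces. The two local constructions needed for
this are in \S2 and \S3, the theorem is proved in \S4, and its consequences are
drawn in \S5.

\section{MATCHED PAIRS IN THE TANGENT BUNDLE}

Everything is of class $C^\infty$, and a foliation is identified with its
tangent bundle. We write $S^1 = \R/\Z$.

\begin{df}
A {\em splitting} of a manifold $M$ is a pair $(A,B)$ of subbundles of $TM$
with $TM = A\oplus B$. It is {\em integrable} if $A$ and $B$ are both
foliations. Two splittings are {\em homotopic} if they are joined by a smooth
family of splittings.
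\end{df}

An integrable splitting is the same as a maximal atlas whose changes of
coordinates have the form $(x,y)\mapsto(f(x),g(y))$. It defines representations
of $A$ on $B$ and of $B$ on $A$, the Bott partial connections
$$
\rho_X(Y) = {\rm pr}_B[X,Y],\qquad \sigma_Y(X) = {\rm pr}_A[Y,X]
\qquad (X\in\Gamma A,\ Y\in\Gamma B),
$$
and these make $(A,B)$ a matched pair in the sense of Mokri \cite{Mokri}. It is
shown in \cite[\S4]{Mackenzie} that a matched pair is equivalent to a vacant
double Lie algebroid, that is, to a double Lie algebroid structure on
$$
\begin{array}{ccc}
A\times_M B & \longrightarrow & B\\[4pt]
\big\downarrow & & \big\downarrow\\[4pt]
A & \longrightarrow & M,
\end{array}
$$
and that it gives rise to a Lie bialgebroid $(A\oplus B^*, A^*\oplus B)$. Call
a vacant double Lie algebroid {\em tangential} if the anchors of $A$ and $B$
add up to an isomorphism $A\oplus B\to TM$. The images of the two anchors are
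then complementary foliations, so tangential vacant double Lie algebroids and
integrable splittings are the same thing.

The complements to a given subbundle form an affine space. Two consequences
will be used. The splittings $(A,B)$ and $(A',B')$ are homotopic as soon as the
subbundles $B$ and $B'$ are homotopic. And two subbundles which have a common
complement are joined by a homotopy which is stationary wherever they agree.

Recall \cite{Haefliger} that a {\em Haefliger structure} of codimension $k$ is
given by a cocycle with values in the groupoid of germs of diffeomorphisms of
$\R^k$. It has a normal bundle of rank $k$, and it can be pulled back along any
smooth map. Every foliation is an example. Two such structures on $M$ are
{\em concordant} if they are the two ends of one on $M\times[0,1]$. We say that
a vector bundle is of {\em Haefliger type} if it is isomorphic to the normal
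bundle of a Haefliger structure. Trivial bundles are of Haefliger type, and so
are flat bundles. In general the condition is a real restriction, by Bott's
vanishing theorem. For a single foliation it is the only one.

\begin{thm} {\bf \cite{Thurston1}, \cite{Thurston2}} \label{thm:thurston}
A subbundle $B$ of the tangent bundle of a closed manifold $M$ is homotopic to
a foliation if and only if $TM/B$ is of Haefliger type. This is always the case
if $B$ has rank at most two, or corank one.
\end{thm}

Much less has been known for two foliations. On open manifolds the
Gromov--Haefliger theory applies to local product structures as it does to
foliations \cite{Haefliger}. If one summand has rank one there is no
difficulty, since line fields are integrable. In dimension three there are finer
results: Hardorp \cite{Hardorp} constructed three foliations in general
position on every closed orientable manifold, and Asaoka, Dufraine and Noda
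\cite{ADN} determined the possible homotopy classes. When both ranks are at least
two, flat bundles give many closed examples, such as those of Kotschick and
Morita \cite{KM} with nonzero signature. The closest general result is that of
Meigniez, quoted as \ref{thm:meigniez} below, in which one foliation is fixed
and the other is allowed to have prescribed tangencies with it. We know of no
earlier general existence theorem for complementary foliations in this range,
even in dimension four.

\begin{thm} \label{thm:main}
Let $(A,B)$ be a splitting of a closed manifold $M$. The following are
equivalent.

{\em (i)} $(A,B)$ is homotopic to an integrable splitting.

{\em (ii)} Each of $A$ and $B$ is homotopic to a foliation.

{\em (iii)} Each of $A$ and $B$ is of Haefliger type.
\end{thm}

It is clear that (i) implies (ii), and (ii) is equivalent to (iii) by
\ref{thm:thurston}. The next three sections prove that these conditions imply
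(i).

\section{DRIFT AND THE FILLING OF HOLES}

A flat connection over a punctured disc, whose holonomy rotates a family of
circles, extends across the puncture as a foliation if one inserts Reeb
components. This construction is Thurston's \cite{Thurston1}. The extension is
no longer transverse to the circles, because they lie in its torus leaves. We
show here that it can be made transverse to curves which drift slightly away
from the circles, provided that the drift has the right direction on average.

Let $D$ be a closed two--dimensional disc, $o$ an interior point, and $\gamma$
an embedded circle in the interior of $D$ which surrounds $o$. Let $N$ be a
compact connected manifold with boundary, and put
$$
W = D\times S^1\times N,
$$
with points $(x,s,t)$. Suppose given a closed 1--form $\vartheta$ on
$D\setminus\{o\}$, a function $u$ on $N$ which vanishes near $\da N$, and a
smooth family $v(s,t)$ of vector fields on $D$. The {\em drift} of $v$ is the
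family of vector fields
$$
\overline v(t) = \int_{S^1} v(s,t)\,ds.
$$

\begin{lem} \label{lem:fill}
Suppose that $\overline v(t)$ is transverse to $\gamma$ for every $t\in N$.
Then for all sufficiently small $\eps>0$, and all $\kappa\in[0,1]$, there is a
two--dimensional foliation $H$ of $W$ with the following properties.

{\em (i)} Near $\da W$ it is defined by $dt = 0,\ ds = \kappa u\vartheta$.

{\em (ii)} It is complementary to every subbundle $V\subset TW$ which projects
isomorphically onto $T(S^1\times N)$ and contains the vector field
$L = \da_s + \eps v$.
\end{lem}

\pf
Choose a closed collar $U$ of $\gamma$ in the interior of $D\setminus\{o\}$,
with a collar coordinate $r\colon U\to[-3,3]$ which vanishes on $\gamma$ and
increases outwards. Since $N$ is compact and connected, we can take $U$ so thin
that $e\,\overline v(t)r>0$ on $U$ for all $t$, where $e=\pm1$ is a fixed sign.
On $U\times S^1\times N$ define
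$$
h(x,s,t) = \int_0^s\bigl(v(s',t)r - \overline v(t)r\bigr)(x)\,ds',
\qquad R = r - \eps h.
$$
The function $h$ is periodic in $s$, and
$$
LR = -\eps\,\da_s h + \eps\, vr - \eps^2\, vh = \eps\,(\overline v r - \eps\, vh).
$$
So for small $\eps$ we have
\begin{equation} \label{eq:LR}
e\,LR>0,\qquad |R-r|<\tfrac12 .
\end{equation}
The hypersurface $R=0$ divides $W$ into an inner part $W_-$, which contains
$\{o\}\times S^1\times N$, and an outer part $W_+$. Put $\xi = ds$ on $W_-$ and
$\xi = ds - \kappa u\vartheta$ on $W_+$. The form $\vartheta$ is bounded on
$W_+$ independently of $\eps$, so for small $\eps$ we have, on both parts,
\begin{equation} \label{eq:xiL}
\xi(L)>0.
\end{equation}

Take $\lambda\colon\R\to[0,1]$ equal to $1$ on $[-1,1]$ and supported in
$(-2,2)$. By (\ref{eq:LR}), the function $\lambda(R)$ extends smoothly by zero
to $W$. Take $\chi\colon N\to[0,1]$ equal to $1$ on the support of $u$ and
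vanishing near $\da N$. Define
$$
\mu = \chi(t)\lambda(R),\qquad \eta = (1-\mu)\,\xi + e\mu\,dR.
$$
The form $\eta$ is smooth across $R=0$, because $(1-\mu)u = (1-\lambda(R))u$
vanishes where $|R|\leq1$. By (\ref{eq:LR}) and (\ref{eq:xiL}) we have
$\eta(L)>0$ everywhere. Since $L$ is tangent to the three--dimensional slices
$t={\rm const}$, the equations
$$
dt = 0,\qquad \eta = 0
$$
define a plane field $H$ of rank two.

To see that $H$ is integrable, restrict to a slice. Off $R=0$ the form $\xi$ is
then closed. Outside the collar $\eta=\xi$. Inside it
$\eta = f(R)\xi + g(R)\,dR$ for certain functions $f$ and $g$, so
$d\eta = f'(R)\,dR\wedge\xi$ and $\eta\wedge d\eta=0$. By continuity this holds
on $R=0$ also.

Near $\da W$ we have $\mu=0$ and $\xi = ds-\kappa u\vartheta$, which gives (i).
If $V$ is as in (ii), a vector in $V\cap H$ is annihilated by $dt$ and is
therefore a multiple of $L$. It is zero because $\eta(L)>0$. The ranks of $H$
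and $V$ add up to $\dim W$, so they are complementary.
\boom

The holonomies which \ref{lem:fill} can absorb are rotations, whereas the drift
which it requires is that of a source or a sink. The next lemma shows that
two rotations together can produce such a drift.

\begin{df}
A {\em rotation field} on a closed annulus $P$ is a vector field which, for
some diffeomorphism $(s,t)\colon P\to S^1\times[-1,1]$, has the form
$u(t)\da_s$, with $u$ vanishing near $t=\pm1$.
\end{df}

When $P$ lies in a surface we extend a rotation field by zero.

\begin{lem} \label{lem:two}
Let $D_o$ be finitely many disjoint closed discs in the interior of $P$, with
centres $o$. There are circles $\gamma_o$ in the interior of $D_o$, surrounding
$o$, and rotation fields $a_1,a_2$ on $P$, such that $a_1+a_2$ is transverse to
every $\gamma_o$.
\end{lem}

\pf
Fix coordinates $(s,t)$ on $P$, and take $a_1 = u(t)\da_s$ with $u=1$ on all
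the discs. Near each $o$ translate the coordinates so that $o=(0,0)$. Choose a
vector field $w$, compactly supported in the interior of $P$, which near each
$o$ equals $\frac12s^2\da_s + st\,\da_t$. Let $\gamma_o$ be a small circle
$s^2+t^2={\rm const}$ in the region where this formula holds. If $g_\delta$ is
the flow of $w$, then $a_2 = -g_\delta^*a_1$ is a rotation field, with respect
to the coordinates $(s,t)\circ g_\delta$. Near $\gamma_o$ we have
$$
a_1+a_2 = -\delta\,[w,\da_s] + O(\delta^2) = \delta\,(s\,\da_s + t\,\da_t) + O(\delta^2),
$$
and this is transverse to $\gamma_o$ for small $\delta>0$.
\boom

\section{INTERLOCKING HOLES IN DIMENSION FOUR}

To fill a hole in one foliation by \ref{lem:fill}, we need the other foliation
to have drift, and hence holonomy. Holonomy can be created by making holes in
the second foliation, but to fill these we need drift in the first. The point
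of this section is that the regress can be closed up. We construct four families
of holes, each of which supplies the drift for the next.

Let $X$ be the closed unit disc in the plane. Let $Y=S^1\times[c,1]$, where
$0<c<1$, with coordinates $(s,\tau)$. We call $\tau=c$ the {\em inner boundary}
of $Y$. On $X\times Y$ the foliation with leaves $X\times\{y\}$ is called
{\em horizontal}, and that with leaves $\{x\}\times Y$ is called
{\em vertical}.

\begin{prop} \label{prop:block}
There are a circle $\gamma$ in the interior of $X$, surrounding the origin, and
a family $v(s)$, $s\in S^1$, of vector fields on $X$ which vanish near $\da X$
and have drift transverse to $\gamma$, such that the following holds. For every
sufficiently small $\eps>0$ there are complementary two--dimensional foliations
$H$ and $V$ of $X\times Y$ for which:

{\em (i)} $H$ is horizontal near the whole boundary;

{\em (ii)} $V$ is vertical near $\da X\times Y$ and near $\tau=1$;

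{\em (iii)} near $\tau=c$, $V$ is spanned by $\da_\tau$ and $\da_s+\eps v$;

{\em (iv)} there is a plane field $K$, horizontal near the boundary, which is
complementary both to $V$ and to the vertical foliation.
\end{prop}

The proof occupies the rest of the section. The indices $i,m,n$ take the values
$1,2$, and we write $i'=3-i$.

\subsection{The cuts}

In a large disc in the plane, take the circles of radius $2$ centred at
$(-1,0)$ and $(1,0)$. They cross at an upper and a lower point. Thicken them to
thin closed annuli $P_1$ and $P_2$. At the upper crossing take two disjoint
parallel short arcs which run along $P_1$ and cross $P_2$ once. At the lower
crossing take two which run along $P_2$ and cross $P_1$ once. We call these four
arcs the {\em cuts} in $X$, and label them $(i,m)$, so that the ends of the cut
$(i,m)$ lie in the interior of $P_i$ and outside $P_{i'}$. We identify the large
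disc with $X$ in such a way that the origin is an end of the cut $(1,1)$.

Choose disjoint thin neighbourhoods of the four cuts, and give parallel cuts the
same coorientation. On the complement of the two ends of the cut $(i,m)$ there
is a map to $S^1$ which winds once as the cut is crossed, and which is constant
outside a compact subset of the chosen neighbourhood. Let $\alpha_{im}$ be its
differential. These closed 1--forms have disjoint supports, they vanish near
$\da X$, and
\begin{equation} \label{eq:alpha}
\alpha_{im} \mbox{ is smooth on } P_{i'}, \mbox{ with period } \pm1
\mbox{ independent of } m.
\end{equation}

For $Y$ we take a second copy of this picture, calling the annuli $Q_1$ and
$Q_2$, and make one change. Remove a small open disc from the lens--shaped
region which lies inside both annuli. Each of the two cuts $(2,m)$ has one end
inside the circle $Q_1$. Prolong the cut from this end, without meeting $Q_1$
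again and keeping the cuts disjoint, until it reaches the new boundary. These
two cuts now have only one end each. Identify the resulting surface with $Y$,
so that the new boundary is the inner one and the two cuts reach it along lines
$s={\rm const}$.

As before we obtain closed 1--forms $\beta_{im}$ with disjoint supports, which
are singular only at the ends of the cuts and vanish near $\tau=1$. The ends of
the cut $(i,m)$ lie in the interior of $Q_i$ and outside $Q_{i'}$, and
\begin{equation} \label{eq:beta}
\beta_{im} \mbox{ is smooth on } Q_{i'}, \mbox{ with period } \pm1
\mbox{ independent of } m.
\end{equation}
We arrange that near the inner boundary
\begin{equation} \label{eq:inner}
\beta_{1m}=0,\qquad \beta_{2m} = f_m(s)\,ds,\qquad
\int_{S^1}f_1\,ds = \int_{S^1}f_2\,ds = \pm1.
\end{equation}

Around each end $o$ of a cut $(i,m)$, in $X$ or in $Y$, choose a closed disc
$D_o$. We take these discs to be disjoint, and so small that $D_o$ lies in the
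chosen neighbourhood of its own cut, in the interior of the annulus with index
$i$, and outside the annulus with index $i'$.

Apply \ref{lem:two} to each of the four annuli. This gives circles
$\gamma_o\subset D_o$, rotation fields $a_{i1},a_{i2}$ on $P_i$, and rotation
fields $b_{i1},b_{i2}$ on $Q_i$, such that
\begin{equation} \label{eq:transv}
\begin{array}{l}
a_{i1}+a_{i2}\ \mbox{ is transverse to }\gamma_o\mbox{ for every end }o\in P_i,\\[2pt]
b_{i1}+b_{i2}\ \mbox{ is transverse to }\gamma_o\mbox{ for every end }o\in Q_i.
\end{array}
\end{equation}
All these choices are now fixed, and only $\eps$ remains free.

\subsection{The foliations outside the holes}

Define $H$ and $V$ by the equations
\begin{equation} \label{eq:H}
H\colon\qquad dy = \eps\sum_{i,m}\alpha_{im}(x)\,b_{im}(y),
\end{equation}
\begin{equation} \label{eq:V}
V\colon\qquad dx = \eps\sum_{i,m}\beta_{im}(y)\,a_{i'm}(x).
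\end{equation}
Thus $H$ consists of the vectors
$(\dot x,\ \eps\sum\alpha_{im}(\dot x)b_{im})$, and similarly for $V$. A term is
read as zero wherever its vector field vanishes identically. The index $i'$ in
(\ref{eq:V}), as against $i$ in (\ref{eq:H}), is essential.

Both plane fields are integrable wherever they are defined. Indeed, near any
point at most one term of (\ref{eq:H}) is nonzero. If this is $df\otimes b$,
the leaves are the graphs of the maps $x\mapsto\exp(\eps f(x)b)(y_0)$. The same
argument applies to (\ref{eq:V}).

The singularities of (\ref{eq:H}) lie in the interiors of the sets
$$
D_o\times Q_i,\qquad o \mbox{ an end of a cut } (i,m) \mbox{ in } X,
$$
which we call the {\em $H$--holes}. Those of (\ref{eq:V}) lie in the interiors
of the {\em $V$--holes}
$$
P_{i'}\times D_o,\qquad o \mbox{ an end of a cut } (i,m) \mbox{ in } Y.
$$

{\em The holes are pairwise disjoint.} For two holes of the same kind this is
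because the discs $D_o$ are disjoint. Consider an $H$--hole $D_o\times Q_i$.
Since $D_o$ misses $P_{i'}$, it can only meet a $V$--hole of the form
$P_i\times D_{o'}$. But then $o'$ is an end of a cut $(i',n)$ in $Y$, and so
$D_{o'}$ misses $Q_i$.

The sum in (\ref{eq:H}) is bounded outside the $H$--holes, and the sum in
(\ref{eq:V}) is bounded outside the $V$--holes. So outside all the holes $H$ is
within $O(\eps)$ of the horizontal and $V$ is within $O(\eps)$ of the vertical.
For small $\eps$ they are complementary there.

\subsection{The foliations inside the holes}

Consider the $H$--hole $D_o\times Q_i$ at an end of the cut $(i,m)$. Use
coordinates $(s,t)$ on $Q_i$ in which $b_{im}=u(t)\da_s$. Only the form
$\alpha_{im}$ is nonzero on $D_o$, so in this hole (\ref{eq:H}) reads
\begin{equation} \label{eq:bdry}
dt=0,\qquad ds=\eps\,u(t)\,\alpha_{im}.
\end{equation}
The hole meets no $V$--hole, so $V$ is given on it by (\ref{eq:V}). The fields
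$a_{i'n}$ vanish on $D_o$, and the equation reduces to
$dx=\eps\sum_n\beta_{i'n}\,a_{in}$. Thus $V$ projects isomorphically onto $TQ_i$
and contains
$$
\da_s+\eps\sum_n\beta_{i'n}(\da_s)\,a_{in}.
$$
By (\ref{eq:beta}) the drift of this sum is $\pm(a_{i1}+a_{i2})$ for every $t$,
and by (\ref{eq:transv}) it is transverse to $\gamma_o$. So \ref{lem:fill}
applies, with $N=[-1,1]$, $\vartheta=\alpha_{im}$ and $\kappa=\eps$. For small
$\eps$ it gives a foliation of the hole which agrees with (\ref{eq:bdry}) near
the boundary and is complementary to $V$. We take this as the definition of $H$
in the hole.

Now consider the $V$--hole $P_{i'}\times D_o$ at an end of the cut $(i,m)$ in
$Y$. Use coordinates $(s,t)$ on $P_{i'}$ in which $a_{i'm}=u(t)\da_s$. In this
hole (\ref{eq:V}) reads $dt=0,\ ds=\eps\,u(t)\,\beta_{im}$. The hole meets no
$H$--hole, so $H$ is given on it by (\ref{eq:H}). The fields $b_{i'n}$ vanish on
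$D_o$, and the equation reduces to $dy=\eps\sum_n\alpha_{in}\,b_{in}$. Thus $H$
projects isomorphically onto $TP_{i'}$ and contains
$$
\da_s+\eps\sum_n\alpha_{in}(\da_s)\,b_{in}.
$$
By (\ref{eq:alpha}) the drift is $\pm(b_{i1}+b_{i2})$, which is transverse to
$\gamma_o$ by (\ref{eq:transv}). So \ref{lem:fill}, with the roles of the two
foliations exchanged, extends $V$ over the hole as a complement to $H$.

Each filling uses only the formula (\ref{eq:H}) or (\ref{eq:V}) for the other
foliation, on a set where that formula is never altered. The fillings can
therefore be carried out independently, and as there are finitely many, one
bound on $\eps$ serves for all. We now have complementary foliations $H$ and $V$
on the whole of $X\times Y$.

\subsection{The boundary conditions}

The forms $\alpha_{im}$ vanish near $\da X$ and the fields $b_{im}$ vanish near
$\da Y$, which gives (i). The fields $a_{im}$ vanish near $\da X$ and the forms
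$\beta_{im}$ vanish near $\tau=1$, which gives (ii). By (\ref{eq:inner}),
condition (iii) holds with
$$
v(s) = f_1(s)\,a_{11}+f_2(s)\,a_{12}.
$$
The drift of $v$ is $\pm(a_{11}+a_{12})$. The origin is an end $o\in P_1$, so we
may take $\gamma=\gamma_o$.

For (iv), fix a function $\varphi\colon X\times Y\to[0,1]$ which is $1$ on the
$V$--holes and $0$ near the $H$--holes. Let $K$ be defined by (\ref{eq:H}) with
the right hand side multiplied by $\varphi$. Then $K$ is smooth everywhere, is
horizontal near the boundary, and is complementary to the vertical. On the
$V$--holes it equals $H$, and so is complementary to $V$. Outside them $K$ and
$V$ are within $O(\eps)$ of the horizontal and the vertical, so they are
complementary there too.

This completes the proof of Proposition \ref{prop:block}.
\boom

\section{THE EXISTENCE THEOREM}

Let $p,q\geq2$, let $\Sigma$ be a closed manifold of dimension $p-2$, and
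consider
$$
C=\Sigma\times D^2\times S^1\times D^{q-1},
$$
with points $(z,x,s,t)$. Here $D^2$ and $D^{q-1}$ are closed unit discs, and we
write $\theta$ for the angular coordinate on $D^2$. Let $V_\Sigma$ be the
$q$--dimensional foliation of $C$ by the copies of $S^1\times D^{q-1}$. A
$p$--dimensional foliation, defined near $\da C$, will be called
{\em rotational} if it is given by
\begin{equation} \label{eq:rot}
dt=0,\qquad ds=u(t)\,d\theta
\end{equation}
for some function $u$ on $D^{q-1}$ which vanishes near $\da D^{q-1}$. It is then
complementary to $V_\Sigma$.

The following is the part of Meigniez's theorem on quasi--complementary
foliations which we need.

\begin{thm} {\bf \cite[\S1]{Meigniez}} \label{thm:meigniez}
Let $M$ be a closed manifold of dimension $p+q$, where $p,q\geq2$. Let $V_0$ be
a $q$--dimensional foliation of $M$ whose tangent bundle is of Haefliger type.
Then there are a $p$--dimensional foliation $G$ of $M$, and finitely many
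disjoint embedded manifolds of the form $C$, such that $G$ is complementary to
$V_0$ outside their interiors, and such that on each of them $V_0=V_\Sigma$ and
$G$ is rotational near the boundary.
\end{thm}

Inside each $C$ the foliation $G$ is given by Thurston's filling and has
tangencies with $V_0$. Meigniez calls these pieces {\em multifold Reeb
components}. He also prescribes the concordance class of $G$. We use neither
this nor the form of $G$ in the interior of $C$.

\begin{prop} \label{prop:C}
Let $G$ be a rotational foliation near $\da C$. There are complementary
foliations $H$ and $V$ of $C$ which agree near $\da C$ with $G$ and $V_\Sigma$
respectively. Relative to a neighbourhood of $\da C$, the foliation $V$ is
homotopic to $V_\Sigma$ as a subbundle, and concordant to it as a Haefliger
structure.
\end{prop}

\pf
Choose $c\in(0,1)$ so that the function $u$ of (\ref{eq:rot}) is supported in
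$|t|<c$. Put $X=D^2$, $Y=S^1\times[c,1]$ and $N=\{|t|\leq c\}$. With
$\tau=|t|$, the manifold $C$ is the union of
$$
C_{\rm out}=\Sigma\times(X\times Y)\times S^{q-2}
\qquad\mbox{and}\qquad
C_{\rm in}=\Sigma\times(X\times S^1\times N).
$$
Take $\gamma$ and $v$ from \ref{prop:block}. For small $\eps$ let $H_4$, $V_4$
and $K$ be the foliations and the plane field which that proposition provides on
$X\times Y$.

On $C_{\rm out}$ define
$$
H=T\Sigma\oplus H_4,\qquad V=V_4\oplus TS^{q-2}.
$$
These are complementary foliations of dimensions $p$ and $q$.

On $C_{\rm in}$ let $V$ be spanned by the commuting vector fields
$\da_s+\eps v,\ \da_{t_1},\dots,\da_{t_{q-1}}$. The drift of $v$ is transverse
to $\gamma$. So \ref{lem:fill} applies to $X\times S^1\times N$, with $o$ the
origin, $\vartheta=d\theta$, the given function $u$, and $\kappa=1$. For small
$\eps$ it gives a two--dimensional foliation, and we let $H$ be the sum of this
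with $T\Sigma$. By \ref{lem:fill}(ii), $H$ is complementary to $V$ on
$C_{\rm in}$.

Near $|t|=c$ the two definitions of $V$ fit together by \ref{prop:block}(iii),
and both definitions of $H$ give $T\Sigma\oplus TX$. By \ref{lem:fill}(i) and
\ref{prop:block}(i),(ii), and because $u$ vanishes on $C_{\rm out}$, we have
$H=G$ and $V=V_\Sigma$ near $\da C$.

The subbundle which is $T\Sigma\oplus K$ on $C_{\rm out}$ and
$T\Sigma\oplus TX$ on $C_{\rm in}$ is a common complement to $V$ and $V_\Sigma$.
They are therefore homotopic, by a homotopy which is stationary near $\da C$.

It remains to construct the concordance. Let $\mathcal F$ be the foliation of
$\Sigma\times X\times Y$, of codimension $p$, with tangent bundle $0\oplus V_4$.
Choose $\delta>0$ so that \ref{prop:block}(iii) holds for $\tau\leq c+\delta$.
On that region $\mathcal F$ is pulled back from $\Sigma\times X\times S^1$.
Choose a smooth function $\psi\colon D^{q-1}\to[c,1]$ which equals $|t|$ for
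$|t|\geq c+\delta$ and is at most $c+\delta$ elsewhere. Then $V$ is the pullback
of $\mathcal F$ along $(z,x,s,t)\mapsto(z,x,s,\psi(t))$. Pull $\mathcal F$ back
to $C\times[0,1]$ along
$$
(z,x,s,t,l)\mapsto\bigl(z,\,x,\,s,\,(1-l)\psi(t)+l\bigr).
$$
The resulting Haefliger structure is $V$ at $l=0$. By \ref{prop:block}(ii) it is
$V_\Sigma$ at $l=1$, and is the pullback of $V_\Sigma$ near
$\da C\times[0,1]$.
\boom

Apply \ref{prop:C} in each of the pieces given by \ref{thm:meigniez}, and keep
$G$ and $V_0$ outside them. We have proved:

\begin{thm} \label{thm:conc}
Let $V_0$ be a foliation of a closed manifold, of dimension and codimension at
least two, whose tangent bundle is of Haefliger type. Then there is a foliation
$V$, concordant to $V_0$ and homotopic to it as a subbundle, which admits a
complementary foliation.
\end{thm}

The hypothesis on the tangent bundle is necessary, since the tangent bundle of
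$V$ is the normal bundle of any complementary foliation.

\medskip\noindent
{\sc Proof of Theorem \ref{thm:main}:} Assume (ii) and (iii). There is nothing
to prove if one summand is zero. If one summand has rank one, deform the other
to a foliation and choose any complementary line field.

Suppose then that both ranks are at least two. By (ii), $B$ is homotopic to a
foliation $V_0$. As a vector bundle $V_0$ is isomorphic to $B$, so by (iii) it is
of Haefliger type. Now \ref{thm:conc} gives an integrable splitting $(H,V)$ in
which $V$ is homotopic to $B$. As noted in \S1, it follows that $(H,V)$ is
homotopic to $(A,B)$.
\boom

\begin{ex}\rm
One cannot in general take $V=V_0$ in \ref{thm:conc}. Let $V_0$ be the foliation
by fibres of the nontrivial $S^2$--bundle over $S^2$. A complementary foliation
would be a flat connection with compact fibre over a simply connected base, and
would trivialize the bundle. On the other hand any plane field complementary to
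$V_0$ has rank two, so by \ref{thm:thurston} the hypothesis of \ref{thm:conc}
holds.
\end{ex}

\section{DOUBLE LIE ALGEBROIDS AND LOCAL PRODUCT STRUCTURES}

We first return to the setting of \cite{Mackenzie}. Homotopic subbundles are
isomorphic, so by the correspondence recalled in \S1, Theorem \ref{thm:main}
gives the following.

\begin{cor}
Let $A$ and $B$ be vector bundles on a closed manifold $M$. The double vector
bundle $A\times_MB$ has the structure of a tangential vacant double Lie algebroid
if and only if $A\oplus B\cong TM$ and both $A$ and $B$ are of Haefliger type.
\end{cor}

An almost para--complex structure is a splitting whose summands have equal rank,
and a para--complex structure is an integrable one \cite{CFG}. So such a
structure on a closed manifold is homotopic to a para--complex structure if and
only if its two eigenbundles are of Haefliger type. In the following cases the
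conditions of \ref{thm:main} hold automatically.

\begin{cor}
Let $M$ be a closed manifold of dimension $n$.

{\em (i)} If $M$ is parallelizable, it has complementary foliations of
dimensions $p$ and $n-p$ for every $p$ with $0<p<n$. In particular, if $n$ is
even then $M$ is para--complex.

{\em (ii)} If $M$ has two everywhere independent vector fields, it has
complementary foliations of dimensions $2$ and $n-2$.

{\em (iii)} If $n\geq4$, every foliation of $M$ of codimension two is concordant
to one which admits a complementary foliation.
\end{cor}

\pf
For (i), trivial bundles are of Haefliger type. By \ref{thm:thurston}, the
quotient of $TM$ by a subbundle of rank two is always of Haefliger type. This
gives (ii) by \ref{thm:main}, and (iii) by \ref{thm:conc}.
\boom

For instance $S^7$ has complementary foliations of dimensions $3$ and $4$, and
every $S^{4k+3}$ has complementary foliations of dimensions $2$ and $4k+1$.

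In dimension four an almost complex manifold need not be complex
\cite{VandeVen}. For product structures there is no such phenomenon.

\begin{thm}
Every splitting of a closed four--manifold is homotopic to an integrable
splitting.

In particular, a closed simply connected four--manifold has a pair of
complementary foliations of positive dimension if and only if $b^+$ and $b^-$
are both odd.
\end{thm}

\pf
Every proper subbundle of the tangent bundle has rank at most two or corank
one. So the first statement follows from \ref{thm:thurston} and \ref{thm:main}.

Let $M$ be simply connected. Its Euler characteristic is positive, so it has no
line field, and its plane fields are orientable. A field of oriented 2--planes
exists if and only if $M$ is almost complex for both orientations
\cite{HH}, \cite{Matsushita}. A closed simply connected oriented four--manifold
is almost complex if and only if $b^+$ is odd \cite[1.4.13]{GS}.
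\boom

Thus the K3 surface, and the connected sum of any odd number of copies of
$S^2\times S^2$, are para--complex manifolds, and each carries a tangential
vacant double Lie algebroid with sides of rank two.

\begin{ex}\rm
The construction is already of interest on Euclidean space. For $p,q\geq2$ embed
$S^{p-2}\times D^2$ in $\R^p$ and $S^1\times D^{q-1}$ in $\R^q$, and apply the
proof of \ref{prop:C} to their product, with $u=0$. Choose the function $\chi$
of \ref{lem:fill} to equal $1$ somewhere. The result is a local product
structure on $\R^p\times\R^q$ which is the standard one outside a compact set,
but in which the horizontal foliation has compact leaves. These are the
components of copies of $S^{p-2}\times S^1\times S^1$.
\end{ex}

Two questions are left open by these results. In \ref{thm:conc} the concordance
class of $V$ is prescribed, but we have not controlled that of its complement.
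Secondly, the argument is confined to two summands. The corresponding problem for
three or more, which includes the existence of $n$ foliations of codimension one
in general position on a parallelizable $n$--manifold, would need a version of
\ref{prop:block} in which the drift itself preserves a product structure.

\end{document}
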